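\documentclass{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\sJ}{\mathsf J}
\newcommand{\fm}{\mathfrak m}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Entanglement of Fibonacci chains]{Ground state entanglement of one-dimensional Fibonacci chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the ground state entanglement entropy of an interval of length $L$ grows in free fermion and spin-$1/2$ chains modulated by the Fibonacci substitution. For the Fibonacci Hamiltonian, whose spectrum is purely singular continuous, we find the order of growth for every coupling, phase and Fermi energy. The area law holds exactly when the Fermi energy lies in the closure of a gap. For almost every filling, the phase-averaged entropy is asymptotic to $\frac c3\log L$, where $c>0$ depends only on the coupling. We also prove a logarithmic law for the XX chain with Fibonacci couplings, and show that the critical Fibonacci Ising chain has entropy $(\frac16+o(1))\log L$, as predicted by Igl\'oi, Juh\'asz and Zimbor\'as. The proofs approximate the entropy by Birkhoff sums along an orbit of the trace map.
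\end{abstract}

\maketitle

\section{Introduction}

Quasicrystals \cite{SBGC} lie between periodic and random media, and the Fibonacci chain is their standard one-dimensional model. Most rigorous work on it goes through the trace map of \cite{KKT,OPRSS}, which replaces long products of transfer matrices by orbits of a polynomial map (see \cite{Su,Cas,DG09,Can,DGY}). Yessen \cite{Y} applied this method to Ising chains. He described the energy spectrum and the Lee--Yang zeros by the points with bounded orbit on a curve of initial conditions, and obtained the free energy from the rate of escape of the other orbits.

Those results concern spectra and thermodynamic functions. Here we use the same dynamical system to study the entanglement of the ground state.

\subsection{Free fermions in a Fibonacci potential}

Consider free fermions on $\Z$ filling all states below a Fermi energy, and let $\cS_L$ be the entanglement entropy of $L$ consecutive sites. Two regimes are well understood. For the free Laplacian, $\cS_L\sim\frac13\log L$ \cite{JK,LSS}, and there are analogous results for periodic operators \cite{PfS}. Under Anderson localization the mean of $\cS_L$ is bounded, which is the \emph{area law} \cite{PS,EPS}. M\"uller, Pastur and Schulte \cite{MPS} asked how much delocalization is needed to violate the area law. They proved a logarithmic lower bound at the critical energies of the weakly disordered random dimer model.

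The remaining spectral type is the singular continuous one. As far as we know, the growth of $\cS_L$ has not been determined for any ergodic operator of this type. We determine it for the Fibonacci Hamiltonian, which has purely singular continuous spectrum for all phases \cite{DKL}. Up to constants, $\cS_L$ counts the scales at which the spectrum is present on \emph{both} sides of the Fermi energy. For almost every filling we obtain an asymptotic formula.

\subsection{Spin chains with Fibonacci couplings}

By the criterion of Luck \cite{Lu}, Fibonacci couplings should be an irrelevant perturbation of the critical Ising chain; for the XX chain they are expected to be marginal. On the basis of renormalization arguments and numerics, Igl\'oi, Juh\'asz and Zimbor\'as \cite{IJZ} predicted logarithmic entropy in both cases. The coefficient should be that of the homogeneous chain in the Ising case, and should define an effective central charge in the XX case. We prove the Ising prediction, and the existence and positivity of the effective central charge.

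Some of our tools have precedents. Comparing the norms of solutions on neighbouring blocks, and deducing bounds on Weyl functions, goes back to \cite{JL,DKL}. The determinant of a Gram matrix of solutions serves as a scale in \cite{KKL}, and rescaled Weyl functions are used for local spectral statistics in \cite{ELS}. What we add is a decomposition of the entropy into renormalization levels, together with a proof that the mean contribution of each group of levels is asymptotically a continuous function of the trace map orbit.

\section{The Fibonacci substitution, blocks on the hull and transfer matrices}

\subsection{The substitution and its blocks}\label{ss:blocks}

Let $S(a)=ab$ and $S(b)=a$, and let $\phi$ be the golden mean. Put $w_{-1}=b$ and $w_k=S^k(a)$, so that $w_{k+1}=w_kw_{k-1}$. Let $\Omega\subset\{a,b\}^\Z$ be the hull of $S$, and $\mu$ its unique shift-invariant probability measure.

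We use the following standard facts \cite{Q}. For each $k$, every $\omega\in\Omega$ is in a unique way a shift of $S^k(\omega')$, where $\omega'\in\Omega$ and the letter $\omega_1$ lies in $S^k(\omega'_1)$. This cuts $\omega$ into copies of $w_k$ and $w_{k-1}$, which we call \emph{$k$-blocks}. The partitions into blocks are nested. If $\omega$ has law $\mu$, then the law of $\omega'$ has density proportional to $|S^k(\omega_1')|$ with respect to $\mu$.

\subsection{Transfer matrices and quadratic forms}\label{ss:forms}

Assign to each letter a \emph{tile}, that is, a finite string of pairs $(t,v)$ with $t>0$ and $v\in\R$. Then $\omega$ defines a Jacobi matrix $H=H_\omega$ on $\ell^2(\Z)$,
\[
(Hu)(m)=t_mu(m+1)+t_{m-1}u(m-1)+v_mu(m),
\]
and blocks become intervals of sites. The \emph{cut} $n$ is the bond between $n$ and $n+1$. A solution of $Hu=zu$ has the \emph{state} $U_n=(u(n+1),t_nu(n))^T$ at this cut, and
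\[
U_n=\frac1{t_n}\begin{pmatrix}z-v_n&-1\\ t_n^2&0\end{pmatrix}U_{n-1}.
\]
Let $M_k(z)\in\SL_2(\C)$ be the transfer matrix across a copy of $w_k$.

Fix $E\in\R$ and a cut $n$. Solutions of $Hu=Eu$ satisfy $u(m)=e_m^TU_n$ for certain vectors $e_m\in\R^2$. For a finite interval $I$, the quadratic form $\sum_{m\in I}|u(m)|^2$ on solutions has the matrix
\[
Q_I=\sum_{m\in I}e_me_m^T .
\]
It is positive definite if $|I|\ge2$. We allow all coordinates on the space of solutions that differ from $U_n$ by an element of $\SL_2(\R)$; moving the cut is such a change. Determinants of forms, and inequalities between forms, do not depend on the coordinates.

Let $Q_k$ be the form of a copy of $w_k$, written in the state at its left end. With $M_k=M_k(E)$ we have
\begin{equation}\label{e:rec}
M_{k+1}=M_{k-1}M_k,\qquad Q_{k+1}=Q_k+M_k^TQ_{k-1}M_k .
\end{equation}
The \emph{energy scale of level $k$} is $\eps_k=\eps_k(E)=(\det Q_k)^{-1/2}$. It decreases strictly for $k\ge2$.

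If $Hu=zu$, let $y_m\in\C^2$ be the coordinates of the solution at energy $E$ that has the same state as $u$ at the cut $m$. With $\sJ=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, a direct computation gives
\begin{equation}\label{e:vop}
y_m=\bigl(1+(z-E)\sJ e_me_m^T\bigr)y_{m-1},\qquad u(m)=e_m^Ty_{m-1}.
\end{equation}

\section{Description of the models and main results}

Let $P=\chi_{(-\infty,E)}(H_\omega)$, $\Lambda=\{1,\dots,L\}$ and $h(p)=-p\log p-(1-p)\log(1-p)$. The entanglement entropy of $\Lambda$ in the Fermi sea, and its phase average, are
\[
\cS_L(E,\omega)=\Tr h(\chi_\Lambda P\chi_\Lambda),\qquad
\overline\cS_L(E)=\int\cS_L(E,\omega)\,d\mu(\omega).
\]
By the Jordan--Wigner transformation, $\cS_L$ is also the entropy of $L$ consecutive spins in the ground state of the XX chain with couplings $t_m$ and field $v_m-E$ \cite{VLRK,JK}.

\subsection{The Fibonacci Hamiltonian}

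In \emph{model} (D) each tile is one site with $t=1$. The potential is $v=\lambda>0$ on $a$ and $v=0$ on $b$. The spectrum $\Sigma$ does not depend on $\omega$. Let $\cN$ be the density of states measure. The \emph{filling} at energy $E$ is $\cN((-\infty,E))$. There are no eigenvalues, so every Fermi projection arises from some $E\in\Sigma$. For such $E$ put
\begin{gather*}
d_\pm(r)=\max\{|x-E|:\ x\in\Sigma,\ 0\le\pm(x-E)\le r\},\\
r_L=\inf\{r:\cN([E-r,E+r])\ge1/L\},\qquad
\mathcal A_L(E)=\int_{r_L}^\infty\frac{\min\{d_-(r),d_+(r)\}}{r^2}\,dr .
\end{gather*}

\begin{thm}\label{t:order}
For every $\lambda>0$ there is $C$ such that, for all $E\in\Sigma$, $\omega\in\Omega$ and $L\ge2$,
\[
C^{-1}\bigl(1+\mathcal A_L(E)\bigr)\le1+\cS_L(E,\omega)\le C\bigl(1+\mathcal A_L(E)\bigr),
\qquad \cS_L(E,\omega)\le C\log L .
\]
If $E$ is an endpoint of a component of $\R\setminus\Sigma$, then $\cS_L$ is bounded. For every other $E\in\Sigma$, $\cS_L\to\infty$.
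\end{thm}

\begin{thm}\label{t:ae}
For every $\lambda>0$ there is $c(\lambda)\in(0,\infty)$ such that, for Lebesgue almost every filling,
\[
\lim_{L\to\infty}\frac{\overline\cS_L(E)}{\log L}=\frac{c(\lambda)}3 .
\]
For these fillings and all large $L$, the ratio $\cS_L(E,\omega)/\log L$ lies between two positive constants, for every $\omega$.
\end{thm}

\subsection{The Fibonacci XX and Ising chains}

In \emph{model} (O) each tile is one site with $v=0$. The hopping is $t=J_a$ on $a$ and $t=J_b$ on $b$, where $J_a\ne J_b$. At $E=0$ this is the XX chain with Fibonacci couplings in zero field.

\begin{thm}\label{t:xx}
In model \textup{(O)}, the limit $\lim_{L\to\infty}\overline\cS_L(0)/\log L$ exists and is finite and positive. For all large $L$, the ratio $\cS_L(0,\omega)/\log L$ lies between two positive constants, for every $\omega$.
\end{thm}

Finally, consider the Ising chain
\[
-\sum_nJ_{\omega_n}\sigma^{(x)}_n\sigma^{(x)}_{n+1}-\Gamma\sum_n\sigma^{(z)}_n,
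\qquad J_a,J_b,\Gamma>0,
\]
at its critical field, which is given by
\begin{equation}\label{e:crit}
(\phi+1)\log\Gamma=\phi\log J_a+\log J_b .
\end{equation}
In \emph{model} (I) the tile of the letter $x$ has two sites, with $v=0$ and hoppings $\Gamma,J_x$. These sites are the two Majorana fermions of one spin. The entropy of $L$ consecutive spins in the quasi-free ground state equals $\frac12\cS_{2L}(0,\omega)$ \cite{VLRK,IJ}.

\begin{thm}\label{t:ising}
Under \eqref{e:crit}, the entropy of $L$ consecutive spins of the Fibonacci Ising chain is $(\frac16+o(1))\log L$, uniformly in $\omega\in\Omega$.
\end{thm}

\begin{rem}
We have no closed formula for the constants in Theorems \ref{t:ae} and \ref{t:xx}. In particular, we do not prove that the second one varies with $J_a/J_b$, as is predicted in \cite{IJZ}.
\end{rem}

\section{Proofs of main results}

An energy is \emph{admissible} if $E\in\Sigma$ in model (D), or $E=0$ in models (O) and (I). Throughout, $E$ is admissible and all levels are at least $5$. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ do not depend on $E$, $\omega$, $L$, the cut or the level. Between symmetric matrices, these signs refer to quadratic forms. Standard identities are collected in Appendix \ref{app}.

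\subsection{Dynamics of the trace map and comparison of blocks}

Put $x_k=\frac12\Tr M_k(E)$ and $p_k=p_k(E)=(x_{k+1},x_k,x_{k-1})$. Then $p_{k+1}=f(p_k)$, where $f(x,y,z)=(2xy-z,x,y)$ is the Fibonacci trace map. It preserves
\[
V=x^2+y^2+z^2-2xyz-1,
\]
and the commutator of $M_k$ and $M_{k-1}$ has trace $2+4V(p_k)$.

In model (O) we have $p_0=(-\frac12(J_a/J_b+J_b/J_a),0,0)$. This point has period six, and $V(p_0)>0$. In model (D) we have $V=\lambda^2/4$, and we use the following results.

\begin{thm}\label{t:known}
In model \textup{(D)} the following hold.
\begin{enumerate}[\upshape(a)]
\item \cite{Su} The points $p_k(E)$ are bounded, uniformly in $k$ and $E\in\Sigma$.
\item \cite{Cas,DG09,Can} The points of the real surface $\{V=\lambda^2/4\}$ with bounded two-sided orbit form a transitive, locally maximal hyperbolic set. Let $\beta_\lambda$ be its measure of maximal entropy.
\item \cite{DG12,DGY} For $\cN$-almost every $E$, the measures $\frac1K\sum_{k\le K}\delta_{p_k(E)}$ converge weakly to $\beta_\lambda$.
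\end{enumerate}
\end{thm}

The works cited in (c) obtain $\cN$ from $\beta_\lambda$ by projection along stable manifolds. The statement above then follows from Birkhoff's ergodic theorem.

\begin{lem}\label{l:pairs}
Fix $V_0>0$ and a bound on $|\Tr A|$, $|\Tr B|$ and $|\Tr AB|$. There is a compact set $\cK\subset\SL_2(\R)^2$ of pairs without a common eigenvector, with the following property. Every pair $(A,B)$ that obeys the bound and has commutator trace $2+4V_0$ is conjugate under $\SL_2(\R)$ to a pair in $\cK$.
\end{lem}

\begin{proof}
The commutator is hyperbolic with fixed eigenvalues; conjugate it to a diagonal matrix $D$. Traces of words are polynomials in the three given traces. For a word $X$, the numbers $\Tr X$ and $\Tr DX$ determine the diagonal of $X$. So the diagonals of $A,B,A^2,B^2,AB,BA$ are bounded. Hence the product of either of $A_{12},B_{12}$ with either of $A_{21},B_{21}$ is bounded.

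A pair with a common eigenvector has commutator trace $2$. Therefore a diagonal conjugation makes $\max(|A_{12}|,|B_{12}|)=\max(|A_{21}|,|B_{21}|)$, and then all entries are bounded. Limits of such pairs still have commutator trace $2+4V_0$.
\end{proof}

\begin{lem}\label{l:pos}
Let $(A_0,A_{-1})$ belong to a compact set of pairs in $\SL_2(\R)$ without a common eigenvector, and let $q_0,q_{-1}\ge0$. Define $A_l,q_l$ by the recursion \eqref{e:rec}. Then
\[
q_4\asymp q_5\asymp(\|q_0\|+\|q_{-1}\|)\cdot1,
\]
with constants depending only on the compact set.
\end{lem}

\begin{proof}
The upper bounds are clear, and $q_5\ge q_4$. By homogeneity and compactness, it suffices to show that $q_4>0$ if $(q_0,q_{-1})\ne0$.

Suppose $y^Tq_4y=0$ with $y\neq0$, and propagate $y$ along $w_4=abaababa$ by the matrices $A_0$ and $A_{-1}$. The resulting vector lies in $\ker q_0$ in front of each $a$, and in $\ker q_{-1}$ in front of each $b$. If $q_0\ne0$, then $\ker q_0$ is a line fixed by the matrices of the words $ab$ and $a$. If $q_{-1}\ne0$, then $\ker q_{-1}$ is a line fixed by the matrices of $baa$ and $ba$. In both cases $A_0$ and $A_{-1}$ have a common eigenvector, a contradiction.
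\end{proof}

\begin{prop}\label{p:comp}
Adjacent $k$-blocks $I,I'$ satisfy $Q_I\asymp Q_{I'}$.
\end{prop}

\begin{proof}
In models (D) and (O), Lemma \ref{l:pairs} gives coordinates in which $M_k$ and $M_{k-1}$ are bounded. Then $M_{k-5}$ and $M_{k-6}$ are bounded as well. Lemma \ref{l:pos} shows that, in any such coordinates,
\begin{equation}\label{e:round}
Q_{k-1}\asymp Q_k\asymp\eps_k^{-1}\cdot1 .
\end{equation}
At the left end of the first block, its own form is $Q_k$ or $Q_{k-1}$. The form of the next block is one of these two, transported by $M_k$ or $M_{k-1}$. The claim follows.

In model (I), the tile of $x$ has transfer matrix $-\operatorname{diag}(\Gamma/J_x,J_x/\Gamma)$. By \eqref{e:crit},
\begin{equation}\label{e:isingM}
M_k=\pm\operatorname{diag}(e^{\delta_k},e^{-\delta_k}),\qquad
\delta_k=(-\phi)^{-k}\log(\Gamma/J_a).
\end{equation}
Apart from its two end tiles, any interval is a union of boundedly many blocks of each level. So all transfer matrices are bounded, and $Q_I\asymp|I|\cdot1$ for $|I|\ge2$.
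\end{proof}

A $(k+1)$-block consists of one or two $k$-blocks, and a $(k+2)$-block of at least two. Hence there are $\theta<1<C$ such that, whenever a $k$-block $I$ lies in a $(k+j)$-block $I'$,
\begin{equation}\label{e:scale}
\theta^{-j}Q_I\lesssim Q_{I'}\lesssim C^jQ_I,\qquad
C^{-j}\eps_k\lesssim\eps_{k+j}\lesssim\theta^j\eps_k .
\end{equation}
Also $\eps_5\asymp1$.

Given a cut $n$, let $Q_{(k)}$ be the form of the $k$-block containing $n+1$. A \emph{$k$-frame} is a choice of coordinates in which $Q_{(k)}$ is scalar. In a $k$-frame $Q_{(k)}\asymp\eps_k^{-1}\cdot1$, and we write $|\cdot|_k$ for the Euclidean norm.

\subsection{Estimates on the Green function}

\begin{lem}\label{l:sol}
Fix $R$. Let $Hu=zu$ with $|z-E|\le R\eps_k$. Let $I$ be the $k$-block containing $n+1$, or one of its two neighbours. Then, with constants depending on $R$,
\[
\sum_{m\in I}|u(m)|^2\asymp\eps_k^{-1}|U_n|_k^2 .
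\]
\end{lem}

\begin{proof}
Work in a $k$-frame. Over the three blocks, $\sum|e_m|^2\lesssim\eps_k^{-1}$. By \eqref{e:vop}, on these blocks $|y_m|\asymp|y_n|$ and
\[
|y_m-y_n|\le\bigl(e^{C|z-E|/\eps_k}-1\bigr)|y_n| .
\]
The first relation gives the upper bound. If $|z-E|\le c_0\eps_k$ with $c_0$ small, the second gives the lower bound, by the triangle inequality in $\ell^2(I)$.

In general, choose $j=j(R)$ with $R\eps_k\le c_0\eps_{k-j}$. Apply the case just proved to a $(k-j)$-block inside $I$, and use \eqref{e:scale}. The finitely many levels $k<5+j$ are covered by compactness.
\end{proof}

Let $G(z)=(H-z)^{-1}$. The Weyl solutions $u^\pm$, the flux $\Phi$ and the $2\times2$ spectral measure $\rho=\rho_n$ at the cut $n$ are defined in Appendix \ref{app}. We say that $\tau\in\R$ \emph{has level} $k$ if $\eps_{k+1}<|\tau|\le\eps_k$.

\begin{lem}\label{l:green}
Let $z=E+i\tau$, where $\tau$ has level $k$.
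\begin{enumerate}[\upshape(a)]
\item $|\tau|\sum_{m>n}|u^+(m)|^2=|\Phi(U_n^+)|\asymp|U_n^+|_k^2$. As $n$ increases, this quantity decays exponentially in the number of $k$-blocks crossed. The same holds for $u^-$ towards the left.
\item For $n\le n'$, the operator $\chi_{\le n}G(z)\chi_{>n'}$ has rank one and norm $\lesssim|\tau|^{-1}\exp(-c(n'-n)\phi^{-k})$.
\item $\tau^2\int|x-z|^{-2}\rho(dx)\asymp Q_{(k)}^{-1}$.
\item If $I$ is an interval with $|I|\lesssim\phi^{k-j}$, where $0\le j\le k-5$, then $\|G(z)\chi_I\|_{\HS}\lesssim\theta^{j/2}|\tau|^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
The equality in (a) is \eqref{e:flux}, and $|\Phi(U)|\le|U|_k^2$. Lemma \ref{l:sol} gives the opposite bound. Taking $n$ at the left end of a block, we see that each $k$-block carries a fixed fraction of the mass of $u^+$ from that block onward. This proves (a). Part (b) follows from (a), \eqref{e:G} and $\|G(z)\|\le|\tau|^{-1}$.

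The numbers $\Phi(U_n^\pm)$ have opposite signs and size $\asymp|U_n^\pm|_k^2$. So the directions of $U_n^+$ and $U_n^-$ are uniformly separated, and $|W|\asymp|U_n^+|_k|U_n^-|_k$. Now (a) and \eqref{e:rho} show that the left side of (c) is $\asymp\eps_k\cdot1$ in a $k$-frame. This is (c).

Applying (c) at the cut $m-1$ gives $\tau^2\|G(z)\delta_m\|^2\asymp e_m^TQ_{(k)}^{-1}e_m$. The $k$-blocks that meet $I$ have comparable forms. So the sum over $m\in I$ is $\asymp\Tr(Q_{(k)}^{-1}Q_I)\lesssim\theta^j$, by \eqref{e:scale}.
\end{proof}

\begin{cor}\label{c:mass}
There is $R\geq 1$ such that
\begin{equation}\label{e:mass}
\rho\{|x-E|\le\eps_k\}\lesssim Q_{(k)}^{-1}\lesssim\rho\{\eps_k/R\le|x-E|\le R\eps_k\}.
\end{equation}
In particular $E$ is not an eigenvalue. In model \textup{(D)},
\begin{equation}\label{e:dos}
\cN\{|x-E|\le\eps_k\}\lesssim\phi^{-k}\lesssim\cN\{|x-E|\le R\eps_k\}.
\end{equation}
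\end{cor}

\begin{proof}
The first bound in \eqref{e:mass} follows from Lemma \ref{l:green}(c). Apply it at the levels $k\pm j$, and use \eqref{e:scale} together with $Q^{-1}=\sJ Q\sJ^T/\det Q$. In a $k$-frame we obtain
\begin{equation}\label{e:tails}
\rho\{|x-E|\le\eps_{k+j}\}\lesssim\theta^j\eps_k,\qquad
\rho\{|x-E|\le\eps_{k-j}\}\lesssim\theta^j\eps_{k-j}^2/\eps_k .
\end{equation}
Similarly $\rho(\R)\lesssim\theta^k/\eps_k$. Take $\tau=\eps_k$ in Lemma \ref{l:green}(c). By these bounds, the part of the integral outside the annulus in \eqref{e:mass} is an arbitrarily small fraction of the whole when $R$ is large. This gives the second bound.

For \eqref{e:dos}, apply \eqref{e:mass} at the cut $m-1$ and sum the upper left entries over $m$ in a $k$-block $I$. We have $\sum_{m\in I}e_m^TQ_I^{-1}e_m=2$, and $\cN$ is the spatial average of the spectral measures of the $\delta_m$.
\end{proof}

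\subsection{Decomposition of the entropy into levels}

Define $\eta$ on $[0,\frac12]$ by $\eta(\sqrt{p(1-p)})=h(p)$. It is $C^1$, with $\eta(0)=\eta'(0)=0$ and $s^2\lesssim\eta(s)\lesssim s$. For a trace class operator $Y$ with $\|Y\|\le\frac12$, put $\Ent Y=\Tr\eta(|Y|)$. This is additive over direct sums and unchanged by taking adjoints. Mirsky's inequality $\sum_j|s_j(Y)-s_j(Y')|\le\|Y-Y'\|_1$ for singular values \cite{Bh} gives
\begin{equation}\label{e:lip}
|\Ent Y-\Ent Y'|\lesssim\|Y-Y'\|_1 .
\end{equation}

Let $g_k(x)=\frac1\pi\arctan((x-E)/\eps_k)$, so that $g_k(H)=\frac1{2\pi}\int_{|\tau|>\eps_k}G(E+i\tau)\,d\tau$, with a principal value at infinity. For a cut $n$ and $k\le l$, set
\[
Y_k=\chi_{\le n}\,g_k(H)\,\chi_{>n},\qquad Y_{k,l}=Y_l-Y_k,\qquad
\sigma_{k,l}=\sigma^{(n)}_{k,l}=\Ent Y_{k,l}.
\]
These operators have norm at most $\frac12$. Since $\|\chi_{\le n}G(E+i\tau)\chi_{>n}\|_1\lesssim\min(|\tau|^{-1},\tau^{-2})$, we have
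\begin{equation}\label{e:triv}
\|Y_5\|_1\lesssim1,\qquad \sigma_{k,l}\lesssim\|Y_{k,l}\|_1\lesssim l-k .
\end{equation}
From now on $K=\max(5,\lfloor\log_\phi L\rfloor)$.

\begin{prop}\label{p:levels}
We have
\begin{align}
\cS_L&=\sigma^{(0)}_{5,K}+\sigma^{(L)}_{5,K}+O(1),\label{e:two}\\
\sigma_{k,l'}&=\sigma_{k,l}+\sigma_{l,l'}+O(1)\qquad(k\le l\le l').\label{e:add}
\end{align}
\end{prop}

\begin{proof}
Write $Y\sim Y'$ if $\|Y-Y'\|_1\lesssim1$. Let $X=\chi_{\Lambda^c}P\chi_\Lambda$. Then $X^*X=\chi_\Lambda P\chi_\Lambda-(\chi_\Lambda P\chi_\Lambda)^2$, so $\cS_L=\Ent X$.

As $l\to\infty$, $g_l(H)$ converges strongly to $\frac12-P$. The operator $\chi_{\Lambda^c}G\chi_\Lambda$ has rank at most two. By Lemma \ref{l:green}(d), the values of $\tau$ of level $K+j$ contribute $O(\theta^{j/2})$ to the trace norm of its integral. Hence $-X\sim\chi_{\Lambda^c}g_K(H)\chi_\Lambda$.

Let $L'=\lfloor L/2\rfloor$. By Lemma \ref{l:green}(b), level $K-j$ contributes $O(\exp(-c\phi^j))$ to the trace norm of $\chi_{\le0}g_K(H)\chi_{>L'}$. The range $|\tau|>\eps_5$ contributes $O(1)$. So this operator is $\sim0$, and so is $\chi_{>L}g_K(H)\chi_{\le L'}$. Therefore
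\[
-X\sim\chi_{\le0}\,g_K(H)\,\chi_{(0,L']}\ \oplus\ \chi_{>L}\,g_K(H)\,\chi_{(L',L]} .
\]
The two summands are $\sim Y_K^{(0)}$ and $\sim(Y_K^{(L)})^*$. Now \eqref{e:lip} and \eqref{e:triv} give \eqref{e:two}.

For \eqref{e:add}, let $I=\{m:|m-n|\le\phi^l\}$. Summing over levels in the same way, Lemma \ref{l:green}(b) gives $Y_{k,l}\sim\chi_IY_{k,l}\chi_I$, and Lemma \ref{l:green}(d) gives $Y_{l,l'}\sim\chi_{I^c}Y_{l,l'}\chi_{I^c}$. So $Y_{k,l'}$ is within $O(1)$ of the direct sum of these two operators, in trace norm.
\end{proof}

We also need a lower bound. Fix a large constant $R_1\ge R\sup\eps_k/\eps_{k+1}$; one more requirement on its size appears in Section \ref{ss:ae}. Put
\[
B_k^\pm=E\pm[\eps_k/2R_1,\,2R_1\eps_k],\qquad
D_k=\Tr\bigl(\rho(B_k^-)\,\sJ\,\rho(B_k^+)\,\sJ^T\bigr)\ge0 .
\]
Let $k\le K$. For $(x,y)\in B_k^-\times B_k^+$ we have $|g_K(x)-g_K(y)|\gtrsim1$ and $|x-y|\lesssim\eps_k$. These rectangles have bounded overlap. Hence \eqref{e:hs} and $\eta(s)\gtrsim s^2$ give
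\begin{equation}\label{e:lower}
1+\sigma_{5,K}\gtrsim\|Y_K\|_{\HS}^2\gtrsim\sum_{k=5}^K\eps_k^{-2}D_k .
\end{equation}

\subsection{Proof of Theorem \ref{t:order}}

Call a level $k$ \emph{two-sided} if $\Sigma$ meets both windows $E\pm[\eps_k/R_1,R_1\eps_k]$. Let $N_K$ be the number of two-sided levels in $[5,K]$. A \emph{run} is a maximal interval $[k_1,k_2]\subset[5,K]$ of levels that are not two-sided. There are at most $N_K+1$ runs.

By \eqref{e:mass}, $\Sigma$ meets the annulus $\{\eps_k/R\le|x-E|\le R\eps_k\}$ for every $k$. The annulus of level $k+1$ lies in the union of the windows of level $k$. So along a run, the side of $E$ on which the window meets $\Sigma$ cannot change. It follows that
\begin{equation}\label{e:run}
\text{on one side of $E$, no point of $\Sigma$ has distance in $[\eps_{k_2},\eps_{k_1}]$ from $E$.}
\end{equation}

\emph{Step 1: $1+\mathcal A_L\asymp1+N_K$.}
By \eqref{e:dos} and \eqref{e:scale}, $r_L\asymp\eps_K$. The integrand of $\mathcal A_L$ is at most $1/r$, and its integral over $r\ge\eps_5$ is $O(1)$. By \eqref{e:run}, its integral over the range $[\eps_{k_2},\eps_{k_1}]$ of a run is at most $1$. The rest of $[\eps_K,\eps_5]$ consists of $O(1+N_K)$ intervals $[\eps_{k+1},\eps_k]$, each contributing $O(1)$.

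Conversely, if $k$ is two-sided, the integral over $[R_1\eps_k,2R_1\eps_k]$ is $\gtrsim1$. These intervals have bounded overlap.

\emph{Step 2: $1+\cS_L\gtrsim N_K$.}
Let $k$ be two-sided, and let $E'\in\Sigma$ lie in its right window. Lemma \ref{l:sol} with $z=E'$ shows that the forms $Q_{(k)}$ at $E$ and at $E'$ are comparable, when both are written in the state at the cut. In particular $\eps_k(E')\asymp\eps_k(E)$.

Choose a fixed $j$ with $R\eps_{k+j}(E')\le\eps_k(E)/2R_1$. Then \eqref{e:mass}, at the energy $E'$ and the level $k+j$, gives $\rho(B_k^+)\gtrsim Q_{(k)}^{-1}$. The same holds for $B_k^-$. Computing in a $k$-frame, we get $D_k\gtrsim\eps_k^2$. Now use \eqref{e:lower} and \eqref{e:two}.

\emph{Step 3: $\cS_L\lesssim1+N_K$.}
The operator $T=(1-P)\chi_\Lambda P$ has the same non-zero singular values as $X$, so $\cS_L\lesssim\|T\|_1$. Put $Z=|H-E|$. Then $ZT+TZ=(1-P)[H,\chi_\Lambda]P$, and therefore
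\[
T=e^{-Z/\eps_K}Te^{-Z/\eps_K}+\int_0^{1/\eps_K}e^{-sZ}(1-P)[H,\chi_\Lambda]Pe^{-sZ}\,ds .
\]
By Lemma \ref{l:green}(d), the trace norm of the first term is at most
\[
\|e^{-Z/\eps_K}\chi_\Lambda\|_{\HS}^2\lesssim\eps_K^2\|G(E+i\eps_K)\chi_\Lambda\|_{\HS}^2\lesssim1 .
\]

The range $s\le1/\eps_5$ of the integral contributes $O(1)$. The commutator is a sum of two terms $\pm$\eqref{e:comm}, one for each of the cuts $0$ and $L$. Write either term in a $k$-frame at its cut. Its contribution over $1/\eps_k\le s\le1/\eps_{k+1}$ has trace norm $\lesssim\eps_k^{-1}\sqrt{a_+a_-}$, where
\[
a_\pm=\Tr\int_{\pm(x-E)>0}e^{-2|x-E|/\eps_k}\,\rho(dx).
\]
Lemma \ref{l:green}(c) gives $a_\pm\lesssim\eps_k$, so every level contributes $O(1)$.

Suppose now that $k$ lies in a run, and consider the side given by \eqref{e:run}. The points with $|x-E|\le\eps_{k_2}$ contribute $O(\theta^{k_2-k}\eps_k)$ to the corresponding $a_\pm$, by \eqref{e:tails}. The points with $|x-E|\ge\eps_{k_1}$ contribute $O(\theta^{k-k_1}\eps_k)$, by Lemma \ref{l:green}(c) and the bound $e^{-2y}\lesssim y^{-1}(1+y^2)^{-1}$. Summing two geometric series, we see that a whole run contributes $O(1)$. This proves Step 3.

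The three steps give the two-sided estimate, and $N_K\le K$ gives $\cS_L\lesssim\log L$. If $\Sigma$ does not accumulate at $E$ from one side, then $N_K$ is bounded. Conversely, if $N_K$ is bounded, then \eqref{e:run} shows that $\Sigma$ does not accumulate at $E$ from one side. \qed

\subsection{Proof of Theorem \ref{t:ae}}\label{ss:ae}

The main point is that the trace map determines the mean contribution of a group of levels.

\begin{prop}\label{p:cont}
In models \textup{(D)} and \textup{(O)}, for each $\ell\ge1$ there is a continuous function $\Theta_\ell$ on $\R^3$ such that, uniformly over admissible $E$,
\[
\int\sigma^{(0)}_{k,k+\ell}\,d\mu-\Theta_\ell(p_k(E))\longrightarrow0\qquad(k\to\infty).
\]
\end{prop}

\begin{proof}
Take a sequence of pairs $(k,E)$ with $k\to\infty$ and $p_k(E)\to p$. We show that, along a subsequence, the integral converges to a number that depends only on $p$. This suffices: the number is continuous on the compact set of such limits $p$, by a diagonal argument, and it extends continuously to $\R^3$.

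\emph{Step 1: the quadratic forms converge.}
Fix a pair $(A_0,A_{-1})$ in $\SL_2(\R)$ with the traces prescribed by $p$. An absolutely irreducible real pair is determined by its traces up to real conjugation. So, by Lemma \ref{l:pairs}, along a subsequence there are real matrices $F$, of constant determinant $\kappa=\pm1$, such that
\[
F^{-1}M_{k+l}F\to A_l\qquad\text{for every }l\in\Z .
\]
Here $A_{l+1}=A_{l-1}A_l$, a recursion that can be solved in both directions. By \eqref{e:round} and \eqref{e:scale}, we may also assume that $\eps_kF^TQ_{k+l}F\to q_l>0$ for every $l$. The limits satisfy \eqref{e:rec}, and $\det q_0=1$.

The pairs $(A_l,A_{l-1})$ have uniformly bounded traces and the same commutator trace. Consider the linear map $(q_{l-1},q_l)\mapsto(q_{l+4},q_{l+5})$ on the cone of pairs of non-negative forms. By Lemmas \ref{l:pairs} and \ref{l:pos}, its image has bounded diameter in the Hilbert projective metric, uniformly in $l$. By Birkhoff's theorem \cite{Bi}, these maps contract that metric by a fixed factor. So any two positive solutions on $\Z$ are proportional. Thus $(q_l)$ depends only on $p$, and so does the limit of $\eps_{k+\ell}/\eps_k$.

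\emph{Step 2: the transfer matrices converge.}
Put $\widehat M_l(\zeta)=F^{-1}M_{k+l}(E+\kappa\eps_k\zeta)F$, and cut $w_{k+l}$ into its $(k+l-j)$-blocks $I$. Let $\widehat Q_I=\eps_kF^TQ_IF$, where $Q_I$ is written in the state at the left end of $w_{k+l}$. For fixed $l$, \eqref{e:scale} gives $\max_I\Tr\widehat Q_I=O(\theta^j)$ and $\sum_I\Tr\widehat Q_I=O(1)$. By \eqref{e:vop} and the identity $F^{-1}\sJ=\kappa\sJ F^T$,
\[
\widehat M_l(\zeta)=\widehat M_l(0)\prod_I\bigl(1+\zeta\sJ\widehat Q_I\bigr)+O(\theta^j),
\]
locally uniformly in $\zeta$, with later blocks on the left. For fixed $j$, the first term on the right converges to an expression in the $A$'s and $q$'s. Letting $j\to\infty$, we see that $\widehat M_l$ converges to an entire matrix function that depends only on $p$.

\emph{Step 3: the Weyl functions converge.}
Fix $j$ and $\omega'\in\Omega$. Consider the sequence $S^{k-j}(\omega')$, with the cut $0$ at the left end of $S^{k-j}(\omega'_1)$. At $z=E+\kappa\eps_k\zeta$, normalize the Weyl solutions by
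\[
F^{-1}U_0^\pm=(\fm_\pm(\zeta),1)^T .
\]
The vectors $F^{-1}U^+$ at successive ends of $(k-j)$-blocks are obtained by applying $\widehat M_{-j}$ and $\widehat M_{-j-1}$, in the order prescribed by $\omega'$. At each of these cuts, $|F^{-1}U|\asymp|U|_k$ with constants depending on $j$.

Let $\zeta\in i\R\setminus\{0\}$. By Lemma \ref{l:green}(a), the vectors above decay exponentially, uniformly along our sequence. The same lemma shows that $\fm_\pm(\zeta)$ stay in compact subsets of opposite open half-planes. So any limit point of $\fm_+(\zeta)$ yields a decaying solution of the limiting recursion. That recursion has determinant one, so any two decaying solutions are proportional.

Hence $\fm_+(\zeta)$ converges, and so does $\fm_-(\zeta)$. These functions map half-planes into half-planes, so by Vitali's theorem they converge locally uniformly on $\C\setminus\R$. The limits depend only on $p$, $j$ and $\omega'$.

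\emph{Step 4: the entropy converges.}
Keep the setting of Step 3, and let $Y=Y_{k,k+\ell}$. Expand $\Tr(Y^*Y)^q$ using \eqref{e:G} and \eqref{e:pair}. The result is a fixed constant times an integral over $2q$ variables $\zeta_i\in i\R$ with $\eps_{k+\ell}/\eps_k<|\zeta_i|\le1$. With cyclic indices, the integrand is
\[
\prod_{i=1}^{2q}\frac1{\fm_+(\zeta_i)-\fm_-(\zeta_i)}\cdot
\frac{\fm_{(-)^i}(\zeta_i)-\fm_{(-)^i}(\zeta_{i+1})}{\zeta_i-\zeta_{i+1}} .
\]
All powers of $\eps_k$ and $\kappa$ cancel. By Step 3, every such moment converges.

Given $\delta>0$, there is a polynomial $\pi$ with $|\eta(s)-s^2\pi(s^2)|\le\delta s$ on $[0,\frac12]$, because $\eta(s)/s$ is continuous and vanishes at $0$. Since $\|Y\|_1\lesssim\ell$, it follows that $\Ent Y$ converges. The limit depends only on $p$, $j$ and $\omega'$.

\emph{Step 5: averaging.}
For a general $\omega$, move the cut $0$ to the left end $n$ of the $(k-j)$-block containing site $1$. This changes $\chi_{\le0}G\chi_{>0}$ by two rank-one operators, each of norm at most $\|G\chi_{(n,0]}\|$. By Lemma \ref{l:green}(d) and \eqref{e:lip}, $\sigma_{k,k+\ell}$ changes by $O(\theta^{j/2})$. We are now in the setting of Step 3.

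By Section \ref{ss:blocks}, the density of the law of $\omega'$ converges uniformly as $k\to\infty$. Dominated convergence shows that $\int\sigma^{(0)}_{k,k+\ell}\,d\mu$ is eventually within $O(\theta^{j/2})$ of a number depending only on $p$ and $j$. Let $j\to\infty$.
\end{proof}

Split $[5,K]$ into consecutive groups of $\ell$ levels, apply \eqref{e:add} and \eqref{e:triv}, and average over the $\ell$ possible offsets. This gives
\begin{equation}\label{e:birk}
\sigma_{5,K}=\frac1\ell\sum_{k=5}^K\sigma_{k,k+\ell}+O(K/\ell+\ell).
\end{equation}
Suppose that the empirical measures of the orbit $(p_k(E))$ converge to a measure $\beta$. By \eqref{e:two}, the shift invariance of $\mu$, \eqref{e:birk} and Proposition \ref{p:cont},
\[
\limsup_{L\to\infty}\Bigl|\frac{\overline\cS_L(E)}{2K}-\frac1\ell\int\Theta_\ell\,d\beta\Bigr|\lesssim\frac1\ell
\qquad\text{for every }\ell .
\]
Hence both of the following limits exist, are finite, and agree:
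\begin{equation}\label{e:formula}
\lim_{L\to\infty}\frac{\overline\cS_L(E)}{\log L}
=\frac2{\log\phi}\,\lim_{\ell\to\infty}\frac1\ell\int\Theta_\ell\,d\beta .
\end{equation}
The measure $\cN$ has no atoms, so the filling maps it to Lebesgue measure on $[0,1]$. By Theorem \ref{t:known}(c), formula \eqref{e:formula} holds with $\beta=\beta_\lambda$ for almost every filling. This defines $c(\lambda)$.

It remains to show that $c(\lambda)>0$. Fix $k$. For $E_0\in\Sigma$, let $I(E_0)$ be the open interval of radius $2R\eps_k(E_0)$ about $E_0$. By \eqref{e:dos}, $\cN(I(E_0))\gtrsim\phi^{-k}$.

Let $E\in\Sigma\cap I(E_0)$ have at least a third of this mass on each side. By Lemma \ref{l:sol}, $\eps_k(E)\asymp\eps_k(E_0)$. By \eqref{e:dos}, for a fixed large $j$ the $\eps_{k+j}(E)$-neighbourhood of $E$ carries less than a third of the mass. So $\Sigma$ has points on both sides of $E$ at distance $\asymp\eps_k(E)$. These constants do not involve $R_1$, and we take $R_1$ so large that $k$ is two-sided for $E$.

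Choose a finite cover of $\Sigma$ by intervals $I(E_0)$ in which no point is covered more than twice. We obtain
\[
\cN\{E:\ k\text{ is two-sided for }E\}\ge\tfrac16 .
\]
Thus $\int N_K\,d\cN\ge(K-4)/6$, and so $1+\int\overline\cS_L\,d\cN\gtrsim\log L$. Since $\overline\cS_L\lesssim\log L$, dominated convergence gives $c(\lambda)>0$. Finally, $1+\cS_L(E,\omega)\asymp1+\overline\cS_L(E)$ by Theorem \ref{t:order}, which proves the last assertion. \qed

\subsection{Proof of Theorem \ref{t:xx}}

The orbit $(p_k(0))$ is periodic, so \eqref{e:formula} applies and the limit exists. The upper bound follows from \eqref{e:two} and \eqref{e:triv}.

Multiplication by $(-1)^m$ conjugates $H$ to $-H$. So, in the coordinates $U_n$, the matrix $\rho(B_k^-)$ is obtained from $\rho(B_k^+)=(\rho_{ij})$ by changing the sign of the off-diagonal entries. Using \eqref{e:mass}, we get
\[
D_k=2\rho_{11}\rho_{22}+2\rho_{12}^2\ge\tfrac12\det\rho(B_k^-\cup B_k^+)\gtrsim\eps_k^2 .
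\]
By \eqref{e:lower} and \eqref{e:two}, $1+\cS_L\gtrsim\log L$ for every $\omega$. \qed

\subsection{Proof of Theorem \ref{t:ising}}

By \eqref{e:isingM}, $M_k=\pm1+O(\phi^{-k})$. So the orbit of the trace map tends to the singular points of the surface $\{V=0\}$. Since $Q_k\asymp\phi^k\cdot1$, the recursion \eqref{e:rec} gives $Q_{k+1}=Q_k+Q_{k-1}+O(1)$. Hence $Q_k=\phi^kq+O(1)$ for some $q>0$.

Choose $F\in\SL_2(\R)$ with $F^TqF$ scalar. Along a subsequence that fixes the signs, the conclusion of Step 1 of Proposition \ref{p:cont} holds with $A_l=\pm1$ and $q_l=\phi^l\cdot1$. The remaining steps use only this conclusion, Proposition \ref{p:comp} and its consequences.

Step 2 gives $\widehat M_l(\zeta)\to\pm\exp(\phi^l\zeta\sJ)$. The decaying solutions of the limiting recursion are eigenvectors of $\sJ$, whatever $\omega'$ is. So Steps 3 and 4 give the same limit for all $j$ and $\omega'$, even if $\omega'$ varies along the sequence (pass to a subsequence on which it converges). Move the cut as in Step 5 and let $j\to\infty$. We obtain
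\[
\sigma^{(n)}_{k,k+\ell}\to\sigma_\ell^*\qquad(k\to\infty),
\]
uniformly in $\omega$ and $n$, where $\sigma^*_\ell$ does not depend on $J_a$, $J_b$ or $\Gamma$.

By \eqref{e:two} and \eqref{e:birk}, $\cS_L(0,\omega)/\log L$ converges uniformly in $\omega$, to a constant that does not depend on these parameters. The choice $J_a=J_b=\Gamma$ satisfies \eqref{e:crit}. It gives the homogeneous chain at half filling, for which $\cS_L\sim\frac13\log L$ \cite{JK}. So the constant is $\frac13$, and $\frac12\cS_{2L}=(\frac16+o(1))\log L$. \qed

\appendix

\section{Identities for Jacobi matrices}\label{app}

The material of this appendix is standard.

For $\im z\ne0$, let $u^\pm$ be non-zero solutions of $Hu=zu$ that are square summable at $\pm\infty$. The \emph{flux} of $U=(\xi_1,\xi_2)^T$ is $\Phi(U)=\im(\xi_1\overline{\xi_2})$. It is invariant under $\SL_2(\R)$.

For solutions $u,\tilde u$ at energies $z,\tilde z$, the equation gives
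\[
\det(U_n,\tilde U_n)-\det(U_{n-1},\tilde U_{n-1})=(z-\tilde z)\,u(n)\tilde u(n).
\]
Summing, we get
\begin{equation}\label{e:pair}
\sum_{m>n}u^+(m)\tilde u^+(m)=-\frac{\det(U^+_n,\tilde U^+_n)}{z-\tilde z},\qquad
\sum_{m\le n}u^-(m)\tilde u^-(m)=\frac{\det(U^-_n,\tilde U^-_n)}{z-\tilde z}.
\end{equation}
The case $\tilde z=\bar z$ reads
\begin{equation}\label{e:flux}
\im z\,\|\chi_{>n}u^+\|^2=-\Phi(U_n^+),\qquad
\im z\,\|\chi_{\le n}u^-\|^2=\Phi(U_n^-).
\end{equation}
With $W=\det(U_n^+,U_n^-)$, the Green function is symmetric and
\begin{equation}\label{e:G}
G(z;m,m')=u^-(m)u^+(m')/W\qquad(m\le m').
\end{equation}

Let $f_1=\delta_{n+1}$ and $f_2=t_n\delta_n$, and put $\rho_n(B)=(\langle f_i,\chi_B(H)f_j\rangle)_{i,j}$. A change of coordinates $U\mapsto FU$ with $F\in\SL_2(\R)$ replaces $(f_1,f_2)$ by the corresponding linear combinations, and $\rho_n$ by $F\rho_nF^T$. Inverses of quadratic forms transform in the same way. By \eqref{e:G},
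\begin{equation}\label{e:rho}
\int\frac{\rho_n(dx)}{|x-z|^2}
=\frac{\|\chi_{>n}u^+\|^2\,U_n^-(U_n^-)^*+\|\chi_{\le n}u^-\|^2\,U_n^+(U_n^+)^*}{|W|^2}.
\end{equation}
The identity
\begin{equation}\label{e:comm}
[H,\chi_{>n}]=f_2f_1^T-f_1f_2^T
\end{equation}
holds in all these coordinates. For $g=g_k$, combining it with $[G,\chi_{>n}]=-G[H,\chi_{>n}]G$ gives
\begin{equation}\label{e:hs}
2\|\chi_{\le n}\,g(H)\,\chi_{>n}\|_{\HS}^2
=\iint\Bigl(\frac{g(x)-g(y)}{x-y}\Bigr)^2\Tr\bigl(\rho_n(dx)\,\sJ\,\rho_n(dy)\,\sJ^T\bigr).
\end{equation}
The measure on the right is non-negative and does not depend on the coordinates.

\end{document}
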